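\documentclass[12pt,a4paper]{amsart}
\usepackage{times,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\Hd}{{\mathcal H}^{d-1}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cB}{\overline{B}}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}

\begin{document}

\title[Unavoidable cones]{Cones that Brownian motion cannot avoid:
McMillan's theorem in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract} \noindent We prove that the directions from which
Brownian motion approaches its exit point from an arbitrary domain in
$\R^d$, $d\geq3$, almost surely fill either a hemisphere or the whole
sphere. This answers a question of Burdzy and extends McMillan's twist
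point theorem to higher dimensions. The hemisphere occurs exactly where
harmonic measure has a density with respect to surface measure, and we
identify this part of the boundary by a Wiener test in cones.
\end{abstract}
\maketitle

\section{Introduction}
\noindent Let $\Omega$ be a connected open subset of $\R^d$, $d\geq3$,
about whose boundary nothing is assumed. We denote Brownian motion by
$X_t$, its law when it starts at $z$ by $P_z$, and the first time
$t\geq0$ at which it lies outside an open set $U$ by $\tau_U$. We put
$\tau=\tau_\Omega$. The open ball, closed ball and sphere of centre $x$
and radius $r$ are $B(x,r)$, $\cB(x,r)$ and $S(x,r)$. A \emph{cone} is a
translate of a set
\[
\Gamma(e,a)=\bigcup_{t>0}B(te,at),\qquad |e|=1,\quad 0<a<1.
\]
When the motion starts in $\Omega$ and $\tau$ is finite, its
\emph{directions of approach} are the limit points of
\[
\frac{X_t-X_\tau}{|X_t-X_\tau|}\qquad\text{as } t\uparrow\tau .
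\]
They form a closed subset $\A$ of the unit sphere. This is a proper
subset precisely when the last stretch of the path avoids some cone with
vertex at $X_\tau$. Our problem is to decide which cones can be avoided
in this way, and at which points of the boundary.

Carroll and Ortega-Cerd\`a \cite{COC} studied the obstacles that
Brownian motion can avoid on its way to infinity, and showed that a
configuration of balls may be unavoidable although it blocks very few
lines of sight. When the destination is a typical boundary point, the
comparison between what can be seen and what can be reached goes back to
McMillan \cite{McM}. He proved that almost every boundary point of a
simply connected plane domain, in the sense of harmonic measure, either
has an inner tangent or is a twist point, around which every path of
approach winds without bound. Harmonic measure is equivalent to length on
the points of the first kind and, by work of Makarov and Pommerenke, is
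singular to length on those of the second; see \cite{GM}.

Burdzy \cite{B90} found a probabilistic form of McMillan's theorem: in
the plane, $\A$ is almost surely a semicircle or the whole circle. He
asked whether $\A$ must be a hemisphere or the whole sphere in every
dimension \cite[Problem~1]{BP}. The planar theory depends on conformal
mapping or on the topology of the plane (see also O'Neill \cite{ON}), and
several of its conclusions are false in space. Harmonic measure may then
have dimension greater than $d-1$ (Wolff \cite{Wo}), and the harmonic
measure of a topological ball may charge a flat set of zero area
(Wu \cite{Wu}). We know of no earlier answer to Burdzy's question for any
$d\geq3$.

\begin{thm}\label{t1}
Let $\Omega$ be any domain in $\R^d$, $d\geq3$. Almost surely on
$\{\tau<\infty\}$, the set $\A$ is either a closed hemisphere or the whole
sphere.
\end{thm}

The exit point determines which alternative occurs. Let $\omega$ be
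harmonic measure on the finite boundary of $\Omega$, from a fixed pole,
and let $\Hd$ be Hausdorff measure. We put
\[
\Theta(x)=\limsup_{r\to0}\frac{\omega(B(x,r))}{r^{d-1}},\qquad
\cR=\{x\in\partial\Omega\colon 0<\Theta(x)<\infty\}.
\]
By the density theorem \cite[Theorem~6.9]{Mat}, $\Hd$ is $\sigma$-finite
on $\cR$ and has the same null sets there as $\omega$. Moreover
\begin{equation}\label{density}
\Hd(\{\Theta=\infty\})=0,\qquad
\omega(E\cap\{\Theta=0\})=0\ \text{ if }\ \Hd(E)<\infty .
\end{equation}
Thus $\omega|_{\cR}$ is the largest part of $\omega$ of the form
$f\,d\Hd$.

\begin{thm}\label{t2}
Almost surely on $\{\tau<\infty\}$, the set $\A$ is a hemisphere if
$X_\tau\in\cR$ and is the whole sphere if $X_\tau\notin\cR$.
\end{thm}

It remains to describe $\cR$ geometrically. The vertices of interior
cones will not do, since small balls can be placed in every cone with
little effect on harmonic measure. What matters is whether the obstacles
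in a cone are avoidable. We call $x\in\partial\Omega$ a \emph{fine cone
point} if, for some $e$ and $a$,
\begin{equation}\label{wiener}
\int_0^1\frac{\capa\big(\cB(x+te,at)\setminus\Omega\big)}{t^{d-2}}\,
\frac{dt}{t}<\infty,
\end{equation}
where $\capa$ is Newtonian capacity. By Wiener's test, this says that the
part of some cone that lies outside $\Omega$ is thin at its vertex $x$.
The fine cone points form a Borel set $\cC$, since countably many pairs
$(e,a)$ suffice and the integrand is upper semicontinuous.

\begin{thm}\label{t3}
The sets $\cR$ and $\cC$ differ by a set of zero $\Hd$-measure.
\end{thm}

Azzam, Hofmann, Martell, Mayboroda, Mourgoglou, Tolsa and Volberg
\cite{Seven} proved that $\omega|_{\cR}$ is rectifiable. We use their
theorem for one implication in each of Theorems~\ref{t2} and \ref{t3},
but not for Theorem~\ref{t1}. The closest predecessor of Theorem~\ref{t3}
is due to Akman, Azzam and Mourgoglou \cite{AAM}, who characterized
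absolute continuity by ordinary cone points for domains whose complement
is large at every boundary point and scale. For Ahlfors regular
boundaries there is a quantitative characterization in \cite{AHMMT}.

The idea behind Theorem~\ref{t1} is as follows. If the path avoids a
downward cone at its exit point, then it does not exit in the upward cone
of any point that it has visited. When this is nearly certain, those
upward cones must be nearly free of obstacles. We assemble a Lipschitz
domain from such cones. It need not be contained in $\Omega$, nor contain
$\Omega$, but with high probability Brownian motion leaves the two
domains at the same instant.

\section{Capacity and Lipschitz domains}
\noindent The letters $c$ and $C$ stand for positive constants that may
change from line to line, and $|E|$ is the volume of $E$. Green functions
$g_G$ have the singularity $|x-y|^{2-d}$, so that a ball of radius $r$
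has capacity $r^{d-2}$.

Let $h_K(x)$ be the probability that Brownian motion from $x$ ever visits
the compact set $K$. Off $K$, and almost everywhere on $K$, this is the
potential of the equilibrium measure $\nu$ of $K$, whose mass is
$\capa K$. Hence, for any ball $B$ of radius $r$,
\begin{equation}\label{upper}
h_K(x)\leq\frac{\capa K}{\dist(x,K)^{d-2}},\qquad
\frac{|K\cap B|}{|B|}\leq\frac1{|B|}\int_Bh_K\leq
C\,\frac{\capa K}{r^{d-2}} .
\end{equation}
If $G$ is a domain containing $K$, the Green potential of $\nu$ in $G$ is
at most $1$, and so
\begin{equation}\label{lower}
P_x(X\text{ visits $K$ before }\tau_G)\geq
\capa K\,\inf_{y\in K}g_G(x,y).
\end{equation}

We make frequent use of L\'evy's zero-one law. Let $\tau_n$ be the exit
times from relatively compact open sets that increase to $U$. If an event
$E$ is determined by the path before $\tau_U$, then
$P(E\mid\mathcal F_{\tau_n})\to1_E$ almost surely. If in addition $E$ is
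unaffected by deleting an initial piece of this path, then $P_x(E)$ is a
bounded harmonic function of $x$, and $P_{X_t}(E)\to1_E$ as
$t\uparrow\tau_U$.

A \emph{graph domain} is the region $D$ above the graph of a Lipschitz
function defined on a hyperplane. We need four classical facts about such
a domain, for which see \cite[Chapter~III]{Bass}.
\begin{itemize}
\item[(L1)] Harmonic measure and $\Hd$ have the same null sets on
$\partial D$ (Dahlberg \cite{Da}).
\item[(L2)] For a Borel set $E\subset\partial D$, the function
$P_x(X_{\tau_D}\in E)$ has nontangential limit $1$ at almost every point
of $E$.
\item[(L3)] The boundary Harnack principle holds: if $y\in\partial D$,
and $u$ and $v$ are positive and harmonic in $D\cap B(y,2r)$ and vanish
continuously on $\partial D\cap B(y,2r)$, then $u/v$ varies by at most a
fixed factor on $D\cap B(y,cr)$.
\item[(L4)] For each $y\in\partial D$ the Martin kernel $m_y$ is positive
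and harmonic in $D$, and tends to $0$ at infinity and on
$\partial D\setminus\{y\}$. The $m_y$-transform $P_x^y$ of Brownian motion
is the law of the path up to $\tau_D$, given that $X_{\tau_D}=y$.
\end{itemize}

The next two lemmas are versions of standard results on minimal thinness,
in the manner of Brelot and Doob \cite{BD} and of Hunt and Wheeden
\cite{HW}.

\begin{lemma}\label{l1}
Let $D$ be a graph domain, $y\in\partial D$ and $B(w,2r)\subset D$, and
let $K\subset\cB(w,r)$ be compact. Then
\[
P_x^y(X\text{ visits }K)\leq C\,r^{2-d}\capa K\qquad
\text{for }x\in D\setminus B(w,2r).
\]
If $|w-y|\leq Ar$, then
\[
P_x^y(X\text{ visits }K)\geq c\,r^{2-d}\capa K\qquad
\text{for }x\in D\setminus B(y,r).
\]
The constants depend only on $d$, $A$ and the Lipschitz constant of $D$.
\end{lemma}

\begin{proof}
By Harnack's inequality, $m_y$ is comparable to $m_y(w)$ on
$\cB(w,3r/2)$. The upper bound therefore follows from \eqref{upper} when
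$x\in S(w,3r/2)$, and then in general from the strong Markov property.

In view of \eqref{lower}, the lower bound follows from
\[
\frac{m_y(x)}{m_y(w)}\leq C\,r^{d-2}g_D(x,w')\qquad
\text{for }w'\in\cB(w,r),\ x\in D\setminus B(y,r/2).
\]
At points of $S(y,r/2)$ at distance at least $cr$ from $\partial D$, both
sides are comparable to $1$ by Harnack's inequality. The estimate extends
to all of $D\cap S(y,r/2)$ by (L3), and then to $D\setminus B(y,r/2)$ by
the maximum principle.
\end{proof}

\begin{lemma}\label{l2}
Let $B(w_j,2r_j)$ be disjoint balls in a graph domain $D$, with $r_j\to0$
and $|w_j-y|\leq Ar_j$ for some $y\in\partial D$. Let
$K_j\subset\cB(w_j,r_j)$ be compact sets with
$\sum r_j^{2-d}\capa K_j=\infty$. Then, $P_x^y$-almost surely, the path
visits infinitely many of the $K_j$.
\end{lemma}

\begin{proof}
Let $H_j$ be the event that $K_j$ is visited. By Lemma~\ref{l1} and the
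strong Markov property, $\sum P_x^y(H_j)=\infty$ and
$P^y_x(H_i\cap H_j)\leq CP^y_x(H_i)P^y_x(H_j)$ for all large $i\neq j$. The
second moment form of the Borel--Cantelli lemma shows that infinitely
many $H_j$ occur with probability at least $1/C$. This bound does not
depend on $x$, so L\'evy's law for the conditioned motion improves it to
$1$.
\end{proof}

Let $\mathcal G$ be the event that $\tau<\infty$, that $\A$ is a closed
hemisphere and that $X_\tau\in\cR\cap\cC$.

\begin{proposition}\label{p1}
If $D$ is a graph domain and $z\in D\cap\Omega$, then $\mathcal G$ holds
$P_z$-almost surely on $\{\tau=\tau_D\}$.
\end{proposition}

\begin{proof}
The complement of $D$ contains a cone, so $\tau_D$ is finite. By (L1) and
Rademacher's theorem, $\partial D$ almost surely has a tangent plane at
$y=X_{\tau_D}$. We condition on $y$ and let $n$ be the inner normal there.
Every direction of approach $v$ satisfies $v\cdot n\geq0$. Conversely, if
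$v\cdot n>0$ and $\lambda$ is small, Lemma~\ref{l2} applies to the balls
$K_j=\cB(y+4^{-j}v,\lambda4^{-j})$ with $j$ large. It gives a direction of
approach within $2\lambda$ of $v$. Using countably many $v$ and $\lambda$,
we see that the directions of approach fill the closed hemisphere.

By (L1) and \eqref{density}, $\Theta(y)<\infty$ almost surely. The set
$\partial D\cap\{\Theta=0\}$ is null for $\omega$, and so for harmonic
measure from $z$. Hence $y\in\cR$ almost surely on $\{\tau=\tau_D\}$.

Finally, let $e$ be the upward direction of $D$ and choose $a<1/8$ so
that $\partial D+\Gamma(e,4a)\subset D$. Put $t_j=(1-a)^j$ and
$K_j=\cB(y+t_je,2at_j)\setminus\Omega$. This set contains
$\cB(y+te,at)\setminus\Omega$ for $t_{j+1}\leq t\leq t_j$. If the integral
\eqref{wiener} diverges at $y$, then $\sum t_j^{2-d}\capa K_j$ diverges. It
still does so along some arithmetic progression of indices that is sparse
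enough for Lemma~\ref{l2} to apply, and so $P_z^y(\tau<\tau_D)=1$. Hence
$y\in\cC$ almost surely on $\{\tau=\tau_D\}$.
\end{proof}

\section{Proof of Theorem~\ref{t1}}
\noindent We prove the stronger statement that
\begin{equation}\label{main}
\mathcal G\text{ holds almost surely on }
\{\tau<\infty,\ \A\neq S(0,1)\}.
\end{equation}
It is a consequence of the following stability result.

\begin{proposition}\label{p2}
Let $\Gamma=\Gamma(e,a)$ with $a\leq1/2$, and let $\delta>0$. There is a
number $\gamma>0$, depending only on $d$, $a$ and $\delta$, with the
following property. If $z\in\Omega$ and
\begin{equation}\label{hyp}
P_z\big(\tau<\infty\text{ and }X_t\notin X_\tau-\Gamma
\text{ for all }t<\tau\big)\geq1-\gamma,
\end{equation}
then there is a graph domain $D$ that contains $z$ and satisfies
$P_z(\tau=\tau_D)\geq1-\delta$.
\end{proposition}

To deduce \eqref{main}, note that the event there is a countable union of
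events
\[
E=\{q<\tau<\infty\text{ and }X_t\notin X_\tau-\Gamma
\text{ for }q\leq t<\tau\},
\]
with $q$ rational and $\Gamma$ taken from a countable family of cones.
Almost surely on $E$ we have $P(E\mid\mathcal F_{\tau_n})\to1$. Once
$\tau_n\geq q$, this conditional probability is at most the left side of
\eqref{hyp} at $z=X_{\tau_n}$. Propositions~\ref{p1} and \ref{p2}, with
$\delta=1/2$, then give $P_{X_{\tau_n}}(\mathcal G)\geq1/2$ for all large
$n$. By L\'evy's law, $\mathcal G$ occurs.

The rest of this section contains the proof of Proposition~\ref{p2}.
Constants depend only on $d$ and $a$, unless a subscript indicates
otherwise. For an open set $U$ we put
\begin{align*}
\beta_U(z)&=P_z\big(\tau_U<\infty\text{ and }
X_{\tau_U}\in X_t+\Gamma\text{ for some }t<\tau_U\big),\\
k_U(z,r)&=P_z(\tau_U\leq r^2).
\end{align*}
We omit the subscript when $U=\Omega$, and we call the event in the first
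line a \emph{violation}. The function $k$ increases with $r$. It is
continuous on $\Omega\times(0,\infty)$, since $P_z(\tau\leq t)$ solves the
heat equation there. We define $p>0$ by
\[
3p=P_0\big(X_{1/2}\in B(-3e/a,1)\text{ and }1/2<|X_1|<1\big),
\]
and fix $N\geq1$ with $P_0(\max_{t\leq1}|X_t|\geq N)\leq p/2$. Then
\begin{equation}\label{kbound}
k(z,r)\leq p/2+h_K(z)\qquad\text{whenever }
K\supset\cB(z,Nr)\setminus\Omega .
\end{equation}
Finally, we write
\[
\Lambda(z,r,L)=\big(\cB(z,r)+\overline\Gamma\big)\cap\cB(z,Lr),
\qquad L\geq1 .
\]

\begin{lemma}\label{l3}
Suppose that $z\in U$ and $k_U(z,r)\leq2p$. Then
\begin{gather}
\capa\big(\Lambda(z,r,L)\setminus U\big)\leq
C_L\,\beta_U(z)\,r^{d-2},\label{free}\\
h_{\cB(z,r)\setminus U}(z)\leq C\beta_U(z).\label{summed}
\end{gather}
\end{lemma}

\begin{proof}
With probability at least $p$ we have
\[
X_{r^2/2}\in B(z-3re/a,r),\qquad r/2<|X_{r^2}-z|<r,\qquad\tau_U>r^2 .
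\]
In that case $B(z,2r)-X_{r^2/2}\subset B(3re/a,3r)\subset\Gamma$. Since
$\Gamma$ is a convex cone, it follows that
$B(z,2r)+\Gamma\subset X_{r^2/2}+\Gamma$.

Let $G\subset B(z,2r)+\Gamma$ be a domain that contains the annulus
$Y=\{r/2\leq|x-z|\leq r\}$, and let $K\subset G\setminus U$ be compact. If
the path goes on, after time $r^2$, to visit $K$ before it leaves $G$,
then it exits $U$ at some point of $G$, and this is a violation. By
\eqref{lower},
\begin{equation}\label{step}
P_z(\text{violation and }X_{\tau_U}\in G)\geq
p\,\capa K\inf_{Y\times K}g_G .
\end{equation}

First take $G=B(z,2r)+\Gamma$. The set $\Lambda(z,r,L)$ is a compact
subset of $G$ that contains $Y$. By scaling, $g_G\geq c_Lr^{2-d}$ for pairs
of its points, and \eqref{free} follows.

Next take $G=\{r/4<|x-z|<2r\}$ and $K=Y\setminus U$. By \eqref{upper}, the
right side of \eqref{step} is at least $c\,h_K(z)$. The same holds with
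$2^{-j}r$ in place of $r$, for every $j\geq0$. The resulting sets $K$ cover
$\cB(z,r)\setminus U$, and no point lies in more than three of the
resulting annuli $G$. Summing over $j$ gives \eqref{summed}.
\end{proof}

We now introduce the set
\[
W=\{z\in\Omega\colon\beta(z)<\epsilon\}.
\]
The number $\epsilon\in(0,1)$ is subject to finitely many smallness
conditions below, each of which involves only $d$ and $a$.

The set $W$ is open. Indeed, if $\cB(z,s)\subset\Omega$ then
\[
u_s(x)=P_x\big(\text{violation, or }\tau<\infty\text{ and }
X_\tau\in\cB(z,s)+\Gamma\big)
\]
majorizes $\beta$. It is harmonic in $B(z,s)$, because the event is
unaffected by deleting the part of the path before it leaves this ball.
Brownian motion from $z$ enters $z-\Gamma$ immediately, so an exit in
$z+\overline\Gamma$ is almost surely a violation. Thus
$u_s(z)\downarrow\beta(z)$ as $s\downarrow0$, and $\beta$ is upper
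semicontinuous. The strong Markov property at $\tau_W$ gives
\begin{equation}\label{stay}
P_z(\tau_W<\tau)\leq\beta(z)/\epsilon .
\end{equation}

We say that $z$ is \emph{safe at scale} $r$ if $z\in W$ and
$k(z,r)\leq p$. Each point of $W$ is safe at all sufficiently small
scales. The next lemma finds a point that is safe at a prescribed scale.

\begin{lemma}\label{l4}
There are constants $\theta\in(0,1/2)$ and $\eta>0$ such that any ball
$B=B(x,R)$ with $|B\setminus W|\leq\theta|B|$ contains a point that is safe
at scale $\eta R$.
\end{lemma}

\begin{proof}
Put $M=(2N+1)/a$ and $\eta=1/(4M+4)$. Suppose that $z$ is safe at scale
$r$. The set $K=\cB(z+Mre,(2N+1)r)\setminus\Omega$ lies in
$\Lambda(z,r,2M)$, so $\capa K\leq C\epsilon r^{d-2}$ by \eqref{free}. By
\eqref{upper}, the mean of $h_K$ over $B'=B(z+Mre,r)$ is at most $p/4$ if
$\epsilon$ is small. By \eqref{kbound}, we have $k(\cdot,2r)\leq p$ on at
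least half of $B'$. Hence either $B'$ contains a point that is safe at
scale $2r$, or at least half of $B'$ lies outside $W$.

Start from any $z_0\in W\cap B(x,R/2)$ and a scale $r_0<\eta R$ at which it
is safe. As long as the first alternative holds, we obtain points $z_n$
that are safe at scale $r_n=2^nr_0$ and satisfy $|z_n-z_0|<(M+1)r_n$. If we
reach $r_n\in[\eta R,2\eta R)$, then $z_n\in B$ and we are done. Otherwise
the second alternative holds for some $r_n<\eta R$. The ball
$B(z_0,2(M+1)r_n)$ is then contained in $B$, and a proportion at least
$\frac12(2M+2)^{-d}$ of it lies outside $W$.

If this happens for every $z_0$, the Hardy--Littlewood maximal inequality
gives
\[
(2^{-d}-\theta)|B|\leq|W\cap B(x,R/2)|\leq C|B\setminus W|
\leq C\theta|B|,
\]
which is false when $\theta$ is small.
\end{proof}

We put $b=a/5$ and
\[
Q(y,t)=B(y+te,bt/2),\qquad
\kappa(x,r)=r^{2-d}\capa\big(\cB(x,r)\setminus\Omega\big).
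\]

\begin{lemma}\label{l5}
There is a constant $\kappa_0>0$ with the following properties.
\begin{itemize}
\item[(i)] If $z\in W$ and $\kappa(z,Nr)\leq\kappa_0$, then
$k(z,r)\neq p$.
\item[(ii)] If $\kappa(y,4Nr)\leq\kappa_0$ and more than half of
$Q(y,r/2)$ lies in $W$, then $\kappa(y,r)\leq C\epsilon$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), suppose that $k(z,r)=p$. We apply \eqref{kbound}, estimating the
obstacles within distance $r$ of $z$ by \eqref{summed} and the others by
\eqref{upper}. This gives $p\leq p/2+C\epsilon+N^{d-2}\kappa_0$, which is
false when $\epsilon$ and $\kappa_0$ are small.

For (ii), let $K=\cB(y,4Nr)\setminus\Omega$. The mean of $h_K$ over
$Q(y,r/2)$ is at most $C\kappa_0\leq p/4$. By \eqref{kbound},
$k(\cdot,2r)\leq p$ on at least half of this ball, so one of its points $z$
is safe at scale $2r$. Since $\cB(y,r)\subset\cB(z,2r)$, the conclusion
follows from \eqref{free} with $L=1$.
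\end{proof}

\begin{proof}[Proof of Proposition~\ref{p2}]
We will choose $T>1$ large in terms of $\delta$, and then $\gamma$ small in
terms of $T$ and $\delta$. By \eqref{hyp}, $\beta(z)\leq\gamma<\epsilon$ and
$P_z(\tau<\infty)>p$. After a translation and a dilation we may therefore
assume that
\[
z=0\in W,\qquad k(0,1)=p .
\]
We define
\begin{gather*}
F=\big\{y\in B(0,T)\colon|Q(y,t)\setminus W|\leq\theta|Q(y,t)|
\text{ for }0<t\leq4T\big\},\\
D=F+\Gamma(e,b).
\end{gather*}

\smallskip\noindent\emph{Step 1: $D$ is a graph domain that contains
$B(0,b/4)$.} By \eqref{stay}, we have
$k_W(0,1)\leq p+\gamma/\epsilon\leq2p$ and
$\beta_W(0)\leq2\gamma/\epsilon$. We apply \eqref{free} with $U=W$ to
$\Lambda=\Lambda(0,1,9T)$, and obtain from \eqref{upper} that
\begin{equation}\label{top}
|\Lambda\setminus W|\leq C_T\,\gamma/\epsilon .
\end{equation}
By the maximal inequality, there is a point $y_0\in B(-e/2,b/4)$ at which
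the maximal function of $1_{\Lambda\setminus W}$ is at most
$C_T\gamma/\epsilon$. For $t\leq4T$ we have
$Q(y_0,t)\subset\Lambda\cap B(y_0,2t)$. Hence $y_0\in F$ if $\gamma$ is
small, and
\[
B(0,b/4)\subset B(y_0+e/2,b/2)\subset D.
\]
Since $F$ is bounded and not empty, $D$ is a graph domain. Its Lipschitz
constant depends only on $b$, and $\overline D+\Gamma(e,b)\subset D$.

\smallskip\noindent\emph{Step 2: the obstacles in $D$ have small
capacity.} For $x$ in $D_T=D\cap B(0,T)$, let
\[
\cT(x)=\{t>0\colon x\in B(y+te,bt)\text{ for some }y\in F\}.
\]
This is a nonempty subset of $(0,4T)$. We claim that
\begin{equation}\label{hull}
\kappa(x,bs)\leq C\epsilon\leq\kappa_0\qquad
\text{for all $s$ in the convex hull of }\cT(x).
\end{equation}

Suppose first that $s=t\in\cT(x)$, and let $y$ be a corresponding point of
$F$. By Lemma~\ref{l4}, some $w\in Q(y,t/2)$ is safe at scale
$r=\eta bt/4$. Since $9b/4<a/2$,
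\[
\cB(x,bt)\subset B(w+te/2,\,9bt/4)\subset
\Lambda\big(w,r,4/(\eta b)\big),
\]
and \eqref{free} gives $\kappa(x,bt)\leq C\epsilon$.

Now suppose that $t'\leq s\leq t$ with $t',t\in\cT(x)$. If $s\geq bt/8$,
then $\kappa(x,bs)\leq C\kappa(x,bt)$. If $s<bt/8$, let $y'\in F$
correspond to $t'$. Then $|x-y'|\leq2s<bt/4$, so that
$\kappa(y',bt/2)\leq C\epsilon$. Because $y'\in F$, Lemma~\ref{l5}(ii) may
be applied at $y'$ repeatedly: its conclusion at one scale implies its
hypothesis at the next when $\epsilon$ is small, and the constant does not
grow. It follows that $\kappa(y',r)\leq C\epsilon$ for all $r\leq bt/2$. We
take $r=3s$ and note that $\cB(x,bs)\subset\cB(y',3s)$. This proves
\eqref{hull}.

The sets $\{x\in D_T\colon t\in\cT(x)\}$, for $t>0$, are open and cover
$D_T$. A partition of unity therefore gives a continuous function $t(x)$ on
$D_T$ whose value lies in the convex hull of $\cT(x)$. We put
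$\rho(x)=bt(x)/N$. By \eqref{hull} and Lemma~\ref{l5}(i),
\begin{equation}\label{gap}
k(x,\rho(x))\neq p\qquad\text{for all }x\in W\cap D_T .
\end{equation}

Since $k(0,1)=p$, the same two results show that $N/b$ is not in the convex
hull of $\cT(0)$. But $1/2\in\cT(0)$ by Step~1, so $\cT(0)\subset(0,N/b)$.
This has two consequences. First, $\rho(0)<1$, and so $k(0,\rho(0))\leq p$.
Second, $-Ne/b\notin D$, because $-Ne/b\in B(y+te,bt)$ with $y\in F$ would
give $t+N/b\in\cT(0)$. Thus $D$ misses the fixed cone $-Ne/b-\Gamma(e,b)$,
which Brownian motion visits almost surely. Hence
\begin{equation}\label{far}
P_0(\tau_{B(0,T)}\leq\tau_D)\leq\alpha(T),
\end{equation}
where $\alpha(T)$ depends only on $d$, $a$ and $T$, and tends to $0$ as
$T\to\infty$.

\smallskip\noindent\emph{Step 3: the path rarely leaves $W$ before $D$.}
Almost surely on $\{\tau<\infty\}$ we have $k(X_{\tau_n},r)\to1$ for every
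$r>0$, where the $\tau_n$ come from an exhaustion of $\Omega$. To see this,
apply L\'evy's law to the events $\{\tau\leq q\}$, $q$ rational, and take
$q$ with $\tau<q<\tau+r^2$.

Suppose that $\tau_W=\tau<\tau_D<\tau_{B(0,T)}$. The function
$k(X_t,\rho(X_t))$ is continuous on $[0,\tau)$ and is at most $p$ at $t=0$.
It tends to $1$ along the times $\tau_n$, because $\rho(X_\tau)>0$. So it
takes the value $p$, contrary to \eqref{gap}. This event therefore has
probability zero, and \eqref{stay} and \eqref{far} give
\begin{equation}\label{early}
P_0(\tau_W<\tau_D)\leq\gamma/\epsilon+\alpha(T).
\end{equation}

\smallskip\noindent\emph{Step 4: the path rarely leaves $D$ at a point of
$W$.} Let $y\in\partial D\cap W\cap B(0,T)$. There is a $t\in(0,4T]$ for
which
\begin{equation}\label{bad}
|Q(y,t)\setminus W|\geq\theta|Q(y,t)| .
\end{equation}
For if not, the opposite strict inequality would hold for all $t\leq4T$ at
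all points near $y$. This is clear for small $t$, because $W$ is open, and
follows from continuity and compactness for the other $t$. Then $y-se\in F$for small $s>0$, which would put $y$ in $D$.

Moreover $t<2|y|/b$. Otherwise $t\geq1/2$, since $|y|\geq b/4$, and
$Q(y,t)\subset B(te,bt)\subset\Lambda$. Then \eqref{bad} contradicts
\eqref{top} when $\gamma$ is small.

We can now apply the lower bound of Lemma~\ref{l1} with $x=0$, $w=y+te$,
$r=bt/2$ and $K=\overline{Q(y,t)}\setminus W$. By \eqref{bad} and
\eqref{upper}, $\capa K\geq c\,r^{d-2}$. Hence $P_0^y(\tau_W<\tau_D)\geq c$,
where $c$ does not depend on $T$. Integrating in $y$ and using
\eqref{early}, we obtain
\begin{equation}\label{late}
P_0\big(X_{\tau_D}\in W\cap B(0,T)\big)\leq
C\big(\gamma/\epsilon+\alpha(T)\big).
\end{equation}

Outside the events in \eqref{stay}, \eqref{far}, \eqref{early} and
\eqref{late}, we have $\tau=\tau_W\geq\tau_D$ and $X_{\tau_D}\notin W$, and
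so $\tau=\tau_D$. The total probability of these events is at most
$C(\gamma/\epsilon+\alpha(T))$. This is less than $\delta$ if we take $T$
large and then $\gamma$ small. Proposition~\ref{p2} is proved, and with it
Theorem~\ref{t1}.
\end{proof}

\section{Proof of Theorem~\ref{t2}}
\noindent By \eqref{main}, $\A$ is almost surely the whole sphere when
$X_\tau\notin\cR$. It remains to show that it is almost surely not the
whole sphere when $X_\tau\in\cR$.

We use \cite[Theorem~1.1]{Seven}: if $E\subset\partial\Omega$ has finite
$\Hd$-measure and $\omega$ is absolutely continuous with respect to $\Hd$
on $E$, then $\omega$-almost all of $E$ is covered by countably many
rotated Lipschitz graphs. This applies to each of countably many pieces of
$\cR$. So we may fix a graph domain $D$ and restrict attention to the event
$X_\tau\in\cR\cap\partial D$.

Let $E=\partial D\setminus\Omega$ and $U=\R^d\setminus E$. On the event in
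question, $\tau=\tau_U$. Let $H$ be the event that $\tau_U<\infty$ and that
the path approaches $X_{\tau_U}$ from every direction. A path that starts
in $D$ and leaves it at a point of $E$ has $\tau_U=\tau_D$, and it avoids a
cone beneath that point. Therefore
\[
P_x(H)\leq1-P_x(X_{\tau_D}\in E)\qquad\text{for }x\in D.
\]
By (L1) and (L2), $P_x(H)$ has nontangential limit $0$ from within $D$ at
every point of $E\setminus Z$, where $\Hd(Z)=0$.

On the other hand, almost surely on $H$ we have $P_{X_t}(H)\to1$ as
$t\uparrow\tau_U$. The upward direction of $D$ is one of the directions of
approach, so along some sequence of times $X_t$ tends to $X_{\tau_U}$
nontangentially in $D$. Thus $X_{\tau_U}\in Z$ almost surely on $H$. Since
$\omega(\cR\cap Z)=0$, the theorem follows.

\section{Proof of Theorem~\ref{t3}}
\noindent Theorem~\ref{t2} and \eqref{main} show that
$\omega(\cR\setminus\cC)=0$, and hence that $\Hd(\cR\setminus\cC)=0$.

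We suppose that $\Hd(\cC\setminus\cR)>0$ and seek a contradiction. There is
then a Borel subset of $\cC\setminus\cR$ of positive measure on which the
integrals \eqref{wiener} are bounded, for one fixed pair $(e,a)$. By the
theorem of Besicovitch and Davies \cite[Chapter~5]{Fal}, it contains a
compact set $E$ for which $\mu=\Hd|_E$ is nonzero and satisfies
$\mu(B(x,r))\leq Cr^{d-1}$ for all $x$ and $r$.

\begin{lemma}\label{l6}
There is a graph domain $D$, whose upward direction $v$ satisfies
$|v-e|<a/4$, such that $\mu(\partial D)>0$.
\end{lemma}

\begin{proof}
We use the relation between conical energy and projections that appears in
the work of Martikainen and Orponen \cite{MO} and of Chang and Tolsa
\cite{CT}.

If $B$ is a closed ball of radius at most $t$, the Newtonian potential of
$\mu|_B$ is at most $Ct$. Hence $\mu(B)\leq Ct\capa(B\setminus\Omega)$, and
so $\int_0^\infty\mu(B(x+te,at))\,t^{-d}\,dt$ is bounded for $x\in E$. A
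point of $B(x+t_0e,at_0/2)$ lies in $B(x+te,at)$ for
$t_0\leq t\leq(1+a/2)t_0$. Therefore
\begin{equation}\label{energy}
\iint_{\pm(y-x)\in\Gamma(e,a/2)}
\frac{d\mu(x)\,d\mu(y)}{|x-y|^{d-1}}<\infty .
\end{equation}

Let $V$ be the set of unit vectors $v$ with $|v-e|<a/4$, and let $\pi_v$ be
the orthogonal projection onto $v^\perp$. The set of $v\in V$ with
$|\pi_v(x-y)|\leq s$ has area at most $C(s/|x-y|)^{d-1}$. It is empty unless
$\pm(y-x)\in\Gamma(e,a/2)$ or $|x-y|\leq5s/a$, and the pairs of the latter
kind have $\mu\times\mu$-measure at most $Cs^{d-1}$. By \eqref{energy} and
Fatou's lemma,
\[
\int_V\int\liminf_{s\to0}
\frac{\mu\{y\colon|\pi_v(x-y)|\leq s\}}{s^{d-1}}\,d\mu(x)\,dv<\infty .
\]
It follows \cite[Theorem~2.12]{Mat} that the image of $\mu$ under $\pi_v$
is absolutely continuous for almost every $v\in V$.

By the Besicovitch--Federer theorem \cite[Theorem~18.1]{Mat}, almost all
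projections of a purely unrectifiable set of finite $\Hd$-measure are null.
So $E$ is not purely unrectifiable, and some $C^1$ hypersurface has
positive $\mu$-measure. Fix $v\in V$ for which the image of $\mu$ is
absolutely continuous. The points of the hypersurface at which $v$ is
tangent project to a null set, by Sard's lemma, and so have zero
$\mu$-measure. Near any other point the hypersurface is part of a Lipschitz
graph over $v^\perp$.
\end{proof}

We replace $E$ by $E\cap\partial D$ and $e$ by $v$. We also decrease $a$ by
at least a half, and so much that $\partial D+\Gamma(e,a)\subset D$. The
integrals \eqref{wiener} remain bounded on $E$. We will show that a path
which leaves $D$ in $E$ eventually stays in $\Omega$.

Put $\lambda=a/5$ and $t_j=(1-\lambda)^j$ for $j\geq0$, and let $Y_j$ be a
maximal $\lambda t_j$-separated subset of $\partial D$. To each pair
$i=(j,y)$ with $y\in Y_j$ we associate
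\begin{gather*}
Q_i=\cB(y+t_je,2\lambda t_j),\qquad
\Delta_i=\partial D\cap B(y,\lambda t_j),\\
\kappa_i=t_j^{2-d}\capa(Q_i\setminus\Omega).
\end{gather*}
The balls $Q_i$ cover the points of $D$ at height at most $1$ above
$\partial D$, and their doubles lie in $D$. If $x\in\Delta_i$ and
$t_{j+1}\leq t\leq t_j$, then $Q_i\subset\cB(x+te,at)$. For each $j$ the
sets $\Delta_i$ have bounded overlap. Hence
\begin{equation}\label{series}
\sum_{i\colon x\in\Delta_i}\kappa_i\leq C\qquad\text{for }x\in E .
\end{equation}

By the exterior cone condition and Harnack's inequality, there is a $c_1>0$
such that $P_w(X_{\tau_D}\in\Delta_i)\geq2c_1$ for all $i$ and all
$w\in Q_i$. We put
\[
u(w)=P_w(X_{\tau_D}\in E),\qquad
K_i=\{w\in Q_i\setminus\Omega\colon u(w)\geq1-c_1\}.
\]
From any point of $K_i$, the path leaves $D$ in $E\cap\Delta_i$ with
probability at least $c_1$. Start the motion at a point $x_0\in D$ outside
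the doubles of all the $Q_i$, and let $\omega_D$ be the law of $X_{\tau_D}$.
The strong Markov property and the upper bound in Lemma~\ref{l1} give
\begin{align*}
c_1P_{x_0}(X\text{ visits $K_i$ before }\tau_D)
&\leq\int_{E\cap\Delta_i}P_{x_0}^x(X\text{ visits }K_i)\,d\omega_D(x)\\
&\leq C\kappa_i\,\omega_D(E\cap\Delta_i).
\end{align*}
By \eqref{series}, the sum over $i$ is finite. So almost surely only
finitely many $K_i$ are visited before $\tau_D$.

The event $X_{\tau_D}\in E$ has positive probability by (L1), and on it
$u(X_t)\to1$. Thus any point of $\R^d\setminus\Omega$ that is visited
shortly before $\tau_D$ lies in some $K_i$. Each $K_i$ is a compact subset
of $D$, so there is a rational $q<\tau_D$ such that $X_t\in\Omega$ for
$q\leq t<\tau_D$. Since $E\subset\partial\Omega$, the Markov property
provides a point $z\in D\cap\Omega$ with
\[
P_z(\tau=\tau_D\text{ and }X_\tau\in E)>0 .
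\]
By Proposition~\ref{p1}, $E$ meets $\cR$. This contradicts the choice of
$E$ and completes the proof.

\section{Two examples}
\noindent Suppose that, near its vertex $x$, a cone meets no obstacles other
than balls $\cB(c_n,r_n)$ that do not contain $x$. By subadditivity of
capacity, \eqref{wiener} holds for a narrower cone as soon as
\[
\sum_n\left(\frac{r_n}{|c_n-x|}\right)^{d-2}<\infty,
\]
the sum being over the balls that meet the cone. This is the series of
\cite{COC}, now centred at a boundary point.

For example, for each large $j$ remove from the upper half-space the closed
balls of radius $4^{-j}$ about those points of the lattice
$j^{-1}2^{-j}\mathbb Z^d$ that satisfy $2^{-j}\leq x_d<2^{1-j}$. No point of
the boundary hyperplane is the vertex of a truncated cone in the resulting
domain. Yet the series in a vertical cone is at most
$C\sum_jj^d2^{-j(d-2)}$, so every point of the hyperplane is a fine cone
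point, and almost every one lies in $\cR$. Thus Theorem~\ref{t3} is false
with ordinary cone points in place of fine ones.

In the other direction, let $\Omega$ be the complement of a compact subset
of a hyperplane that has positive capacity and zero area. Every boundary
point is the vertex of an open half-space in $\Omega$, but $\omega(\cR)=0$.
By Theorem~\ref{t2}, Brownian motion approaches its exit point from every
direction. Thus $\cC$ cannot take the place of $\cR$ in Theorem~\ref{t2}.

\end{document}
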